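# Energy transfer and equipartition in the α-FPUT lattice with site-dependent coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** A three-wave+1 kinetic equation with a Bragg-scattering term was recently proposed, on formal grounds, for the α-FPUT chain with random coefficients. We prove two results about it. First, for $N\ge\epsilon^{-2}$ particles and Gaussian data arbitrarily far from equilibrium, the mode energies of the Hamiltonian chain change at the rate predicted by this equation up to times $\epsilon^{-2}(\log N)^{-15}$. This is the kinetic time up to a power of a logarithm. The proof controls the Jacobian of the perturbation series by matrix concentration and uses no diagrams. Second, when the spectral density of the cubic coefficient is positive, every bounded nonzero initial spectrum generates a global solution of the kinetic equation, and this solution converges to equipartition.

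**Keywords:** FPUT, Wave Turbulence, Disorder, Thermalization

## 1 Introduction

How a weakly anharmonic chain shares its energy among the normal modes has been a central question of statistical physics since the experiment of Fermi, Pasta, Ulam and Tsingou (FPUT) [2]. Wave Turbulence answers it through a kinetic equation, whose time scale $T_{\rm kin}$ is set by the lowest-order resonances [3, 4]. The uniform α-FPUT chain has no three-wave resonances, and the predicted scale is $\epsilon^{-4}$, where $\epsilon$ measures the nonlinearity.

Disorder changes this picture, since the medium can absorb momentum. Wang, Fu, Zhang and Zhao [5] found that it activates three-wave resonances and accelerates thermalization. Migliorelli, Dematteis, Chibbaro and Onorato [1] then obtained an explicit equation for the α-FPUT chain with site-dependent coefficients. It contains a Bragg term and a "three-wave+1" collision term, and it has $T_{\rm kin}=\epsilon^{-2}$. Their derivation is a formal closure. They also show that the entropy increases and infer relaxation to the Rayleigh–Jeans spectrum, but they do not prove existence or convergence of solutions.

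Rigorous derivations reach the kinetic time for the Schrödinger equation in dimension three and higher [6]. In one dimension, individual Feynman diagrams diverge much earlier [7, 8]. The best result we know for an FPUT system is that of Vassilev and Wu [9], who verify the kinetic prediction for the uniform β-chain, to first order in $t/T_{\rm kin}$, for times below $T_{\rm kin}^{2/3}$. For the kinetic equation of that chain, relaxation is known near equilibrium [10]. Other classes of three-wave equations are studied in [11].

This work puts both parts of the picture in [1] on a rigorous basis.

* **Theorem 1** shows that the increment of each mode energy is $\epsilon^2t$ times the collision integral of [1], with relative error $O((\log N)^{14}\epsilon^2t+t^{-1/6})$. The statement is of the same type as that of [9], for a different chain, and it holds up to $T_{\rm kin}$ divided by a power of $\log N$. To our knowledge, no earlier result for an FPUT chain comes within a logarithmic factor of the kinetic time.
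* **Theorem 2** shows that the kinetic equation is globally well posed and drives every bounded nonzero spectrum to equipartition. No smallness is assumed.

Theorem 1 does not reach a fixed multiple of $\epsilon^{-2}$. The two results therefore do not combine into a proof that the chain itself thermalizes.

The main idea is to propagate the operator norm of the Jacobian of each perturbative term with respect to all the random variables. This norm closes under the nonlinearity with only a logarithmic loss. The use of the matrix Khintchine inequality to approach a kinetic time comes from the work of Black, Drogin and Hernández [12] on the linear Anderson model. Estimating random tensors by their flattenings comes from Deng, Nahmod and Yue [13]. We also use Pisier's Gaussian inequality [14] and the dyadic sewing argument of rough-path theory [16].

Section 2 sets up the model. Section 3 counts resonances, and Section 4 controls the perturbative expansion. The two theorems are stated and proved in Section 5, and Section 6 discusses their scope. Two computations are deferred to the appendices.

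## 2 The α-FPUT chain with random coefficients

We study the Hamiltonian of [1] on a ring of $N$ sites,
$$
\mathcal H=\sum_{j}\Big(\frac{p_j^2}{2}+\frac{1+\epsilon\chi_j}{2}\,r_j^2+\epsilon\frac{\alpha_j}{3}\,r_j^3\Big),\qquad r_j=q_{j+1}-q_j .
$$
Following a device of Schrödinger, we interleave the variables into $u\in\mathbb R^{2N}$, with $u_{2j}=r_j$ and $u_{2j-1}=-p_j$. Put $(Au)_x=u_{x-1}-u_{x+1}$ and $(\Pi u)_j=u_{2j}$. With products taken site by site, the equations of motion are
$$
\dot u=Au+\epsilon A\Pi^T\big[\chi\,\Pi u+\alpha\,(\Pi u)^2\big]. \tag{1}
$$
The free flow $S(t)=e^{tA}$ is orthogonal.

Let $\mathbb T=\mathbb R/4\pi\mathbb Z$, and let $\Lambda\subset\mathbb T$ consist of the $2N$ multiples of $2\pi/N$. We define
$$
\hat u(k)=(2N)^{-1/2}\sum_x u_xe^{-ikx/2},\qquad \omega(k)=2\sin(k/2).
$$
Then $A$ acts as multiplication by $-i\omega(k)$. For $0<k<2\pi$, $|\hat u(k)|^2=\omega(k)|a_k|^2$ is the energy of the usual normal mode $a_k$. The negative frequencies carry the complex conjugates. We write $\omega_i=\omega(k_i)$, and similarly for other functions, and $\equiv$ denotes equality modulo $2\pi$.

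We make three assumptions.

**(A1)** The spectral densities $f_\alpha,f_\chi\ge0$ are even, Lipschitz and $2\pi$-periodic, and $f_\chi(0)=0$.

**(A2)** In the unitary Fourier transform on $\mathbb Z_N$, $\hat\alpha=f_\alpha^{1/2}\hat\eta^\alpha$ and $\hat\chi=f_\chi^{1/2}\hat\eta^\chi$, with $\eta^\alpha,\eta^\chi\in\mathbb R^N$. The variables $\hat\eta^\alpha(\kappa),\hat\eta^\chi(\kappa)$, $0\le\kappa\le\pi$, are independent. For $0<\kappa<\pi$ they are either standard complex Gaussians or uniform phases. For $\kappa=0,\pi$ they are standard real Gaussians.

**(A3)** The initial datum $u_0$ is independent of the coefficients. Its modes $\hat u_0(k)$, $0<k<2\pi$, are independent circular complex Gaussians of variance $e_0(k)$, where $e_0\ge0$ is even and Lipschitz on $\mathbb T$. The conserved modes $k=0,2\pi$ are set to zero.

These assumptions cover independent Gaussian $\alpha_j$, as well as ensembles with prescribed amplitudes and random phases. Under the rest of (A1), the condition $f_\chi(0)=0$ holds exactly when the Bragg rate is bounded at the band edge.

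Throughout, $L=\log N$, $N\ge\epsilon^{-2}$, and $N$ is large. Constants, including those implicit in $\lesssim$, depend only on $f_\alpha,f_\chi,e_0$.

## 3 Resonances

The map $\omega:\mathbb T\to[-2,2]$ has two branches. On each of them $dk=\rho(\omega)\,d\omega$, where $\rho(x)=2(4-x^2)^{-1/2}$. We will use
$$
(\rho*\rho)(y)\lesssim\log(8/|y|),\qquad \omega(k)+\omega(K-k)=4\sin(K/4)\cos(k/2-K/4). \tag{2}
$$
Over a time interval of length $h$, an interaction with frequency mismatch $\Omega$ has amplitude at most $2d(\Omega)$, where $d(\Omega)=\min(h,1/|\Omega|)$.

**Lemma 1.** *Let $1\le h\le N$. Uniformly in $c\in\mathbb R$ and $K,k_1\in\mathbb T$:*

(a) *$\int d(c+\omega(k))\,dk\lesssim\sqrt h$. The same holds if $\omega$ is replaced by any sinusoid of period $4\pi$ and amplitude in $[1,4]$. For $\omega$ itself and $|c|\le1$, the bound improves to $L$.*

(b) *$\iint d(c+\omega_2+\omega_3)^2\,dk_2dk_3\lesssim hL$.*

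(c) *$\iint\omega(k)^2\,d\big(\omega(k)+\omega(k')+\omega(K-k-k')\big)^2\,dk\,dk'\lesssim hL$.*

(d) *$\int f_\chi(k_1+k_2)\,d(\omega_1+\omega_2)^2\,dk_2\lesssim h$.*

(e) *$f_\chi(K)\int d\big(\omega(k)+\omega(K-k)\big)^2\,dk\lesssim h$.*

*The bounds remain true if each integral is replaced by $N^{-1}\sum_\Lambda$.*

*Proof.* Moving the wavenumbers by $O(1/N)$ changes $d$ by a bounded factor. It changes the weights by $O(1/N)$, which costs at most $h^2/N\le h$. So it suffices to treat integrals. We estimate the sets where $|\Omega|\le\delta$ and sum over dyadic $\delta\ge1/h$.

In (a) this set has measure $\lesssim\sqrt\delta$. For $|c|\le1$ it has measure $\lesssim\delta$. Part (b) follows from the first formula in (2).

For (c), fix $k=2\theta$ and put $a=|\omega(k)|$ and $b=4|\sin((K-k)/4)|$. By (2), the relevant $k'$ are those for which a sinusoid of amplitude $b$ lies within $\delta$ of $a$. Their measure is
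$$
\lesssim \delta\,(|Q|+\delta^2)^{-1/2},\qquad Q(\theta)=b^2-a^2=6+2\cos2\theta-8\cos(\theta-K/2).
$$
For $|b-a|\ge2\delta$ this follows from the density $(b^2-y^2)^{-1/2}$. Otherwise it follows from the bound $\min(1,\sqrt{\delta/b})$. It remains to show that $\int a^2(|Q|+\delta^2)^{-1/2}d\theta\lesssim L$.

The region $|Q|>a^2$ contributes $O(1)$. In the other region, the identity $Q+Q''=3a^2$ gives $Q''\ge2a^2$. The part of it where $a\simeq2^{-m}$ is a union of boundedly many intervals, on which $|\{|Q|\le s\}|\lesssim2^m\sqrt s$. This part contributes $O(2^{-m}L)$, and we sum over $m$.

For (d), let $\Omega=\omega_1+\omega_2$ and $\omega'(k)=\cos(k/2)$. Since $|\omega_1'^2-\omega_2'^2|\le|\Omega|$, assumption (A1) gives
$$
f_\chi(k_1+k_2)\lesssim\Big|\sin\frac{k_1+k_2}{2}\Big|\le|\omega_1'|+|\omega_2'|\le2|\omega_2'|+|\Omega|^{1/2}. \tag{3}
$$
The first term is the Jacobian of the change of variable $k_2\mapsto\Omega$. For the second, use $|\{|\Omega|\le\delta\}|\lesssim\sqrt\delta$. Each contributes $O(h)$.

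In (e), the integral is $\lesssim h/|\sin(K/4)|$ by (2), while $f_\chi(K)\lesssim|\sin(K/4)|$. ∎

We now pass to the interaction picture $v(t)=S(-t)u(t)$. For a time interval $J$, define
$$
B_J(\eta^\alpha,x,y)=\epsilon A\int_JS(-s)\Pi^T\big[\alpha\;\Pi S(s)x\;\Pi S(s)y\big]ds,
$$
$$
G_J(\eta^\chi,x)=\epsilon A\int_JS(-s)\Pi^T\big[\chi\;\Pi S(s)x\big]ds .
$$
In Fourier variables, with output $k_1$, their kernels are
$$
-\frac{i\epsilon\,\omega_1f_\alpha(\kappa)^{1/2}}{2^{3/2}N}\,\mathbf 1_{k_1\equiv\kappa+k_2+k_3}\int_Je^{i(\omega_1-\omega_2-\omega_3)s}ds,
\qquad
-\frac{i\epsilon\,\omega_1f_\chi(\kappa)^{1/2}}{2N^{1/2}}\,\mathbf 1_{k_1\equiv\kappa+k_2}\int_Je^{i(\omega_1-\omega_2)s}ds. \tag{4}
$$
We regard $B_J$ as a tensor with four legs, namely its output and its three arguments, and $G_J$ as a tensor with three legs. A *flattening* is the matrix obtained by dividing the legs into two nonempty groups, one indexing rows and the other columns. Set
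$$
w(h)=\epsilon\min(h,\sqrt h).
$$

**Lemma 2.** *If $|J|=h\le N$, every flattening of $B_J$ and $G_J$ has operator norm $\lesssim\sqrt L\,w(h)$.*

*Proof.* Let $h\ge1$. Since $\omega$ is odd, we may change signs so that all wavenumbers and frequencies enter with a plus sign.

Suppose one group consists of a single leg. The other indices determine its index up to two choices. The squared norm is therefore at most twice the largest sum of squared entries with that index fixed. For $B_J$, apply Lemma 1(b) if the single leg is a wave leg, and Lemma 1(c) if it is $\kappa$. For $G_J$, apply Lemma 1(d) and (e) respectively.

The remaining flattenings of $B_J$ place two wave legs $k,k'$ against $\kappa$ and the third wave leg $k''$. Split the matrix according to the size of $|\sin(K/4)|$, where $K=k+k'$. A column determines $K$ up to two choices.

* If $|\sin(K/4)|\ge1/4$, the absolute row and column sums are both $\lesssim\epsilon\sqrt h$, by (2) and Lemma 1(a).
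* Otherwise $|\omega(k)+\omega(k')|\le1$. The sum over $k''$ is then $\lesssim\epsilon L$, and the sum over $k$ is trivially $\lesssim\epsilon h$.

Schur's test gives the claim. For $h<1$, use $d\le h$ in the same argument. ∎

## 4 The perturbative expansion

Expanding the solution in powers of $\epsilon$ gives $v_0=u_0$ and
$$
v_n(t)=\sum_{a+b=n-1}\int_0^tB_{ds}\big(\eta^\alpha,v_a(s),v_b(s)\big)+\int_0^tG_{ds}\big(\eta^\chi,v_{n-1}(s)\big). \tag{5}
$$
Here $B_{ds}$ and $G_{ds}$ denote the integrands in the definitions of $B_J$ and $G_J$. Each $v_n(t)$ is a polynomial in $\zeta=(\eta^\alpha,\eta^\chi,u_0)\in\mathbb R^{4N}$. It is homogeneous of degree $n$ in $(\eta^\alpha,\eta^\chi)$.

For a vector-valued polynomial $X(\zeta)$ with Jacobian $\nabla X$, define
$$
[X]_p=\big(\mathbb E\,\|\nabla X\|_{\rm op}^p\big)^{1/p}.
$$
For a random matrix, $\|\cdot\|_p$ denotes the $L^p$ norm of its operator norm.

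### 4.1 A single interaction

We can write $\zeta=\Psi(\xi)$, with $\xi$ a standard Gaussian vector and $\|D\Psi\|_{\rm op}\lesssim1$. For a uniform phase, take $e^{2\pi iF(\xi_\kappa)}$, where $F$ is the normal distribution function. We use two standard inequalities, in which $\xi'$ is an independent copy of $\xi$.

* *Pisier's inequality* [14, Theorem 2.2]. For a smooth function $M$ with values in a finite-dimensional normed space, and $p\ge1$,
$$\|M(\xi)-\mathbb EM\|_p\le\tfrac\pi2\|DM(\xi)\xi'\|_p.$$
* *The matrix Khintchine inequality*, obtained by integrating the tail bound in [15, Theorem 1.5]. For fixed $d_1\times d_2$ matrices $M_i$,
$$
\Big\|\sum_i\xi_i'M_i\Big\|_p\lesssim\sqrt{p+\log(d_1+d_2)}\;\max\Big(\Big\|\sum_iM_iM_i^T\Big\|,\Big\|\sum_iM_i^TM_i\Big\|\Big)^{1/2}.
$$

The two square roots in the maximum are norms of flattenings of the tensor $(M_i)$. They are the ones in which the index $i$ joins the columns or the rows. Pisier's inequality also gives, for centered $X$,
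$$
\|\hat X(k)\|_p\lesssim\sqrt p\,[X]_p . \tag{6}
$$

In the next two lemmas, $P\ge L$ and all exponents lie in $[2,P]$.

**Lemma 3.** *Let $\Theta$ be a deterministic tensor with three or four legs of dimension at most $2N$, all of whose flattenings have norm at most $\sigma$. Let $X,Y$ be centered polynomials in $\zeta$. If $X$ is inserted in one leg and the result is flattened in any way, then*
$$
\|\Theta(X)\|_p\lesssim\sigma\sqrt P\,[X]_p .
$$
*If $X,Y$ are inserted in two of four legs and $1/p\ge1/p'+1/p''$, then*
$$
\|\Theta(X,Y)-\mathbb E\Theta(X,Y)\|_p\lesssim\sigma P\,[X]_{p'}[Y]_{p''}.
$$

*Proof.* For the first bound, Pisier's inequality reduces us to $\Theta(\nabla X\,D\Psi\,\xi')$. Conditionally on $\xi$, this is a Gaussian matrix. Composing one leg with an operator multiplies the norm of each flattening by at most the norm of that operator. The Khintchine inequality now gives the claim.

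For the second bound, Pisier's inequality produces $\Theta(\nabla X\,D\Psi\,\xi',Y)$ and a symmetric term. Conditionally on $\xi$, its $L^p$ norm is at most $C\sqrt P\,\|\nabla X\|_{\rm op}$ times the larger of two flattening norms of $\Theta(\cdot,Y)$. The first bound applies to these flattenings, and Hölder's inequality concludes. ∎

Call an $\mathbb R^{2N}$-valued polynomial $X(\zeta)$ *admissible* if it is centered and commutes with translations of the chain.

**Lemma 4.** *Let $X,Y$ be admissible, $|J|=h\le N$, and $1/p\ge1/p'+1/p''+1/P$. Then $B_J(\eta^\alpha,X,Y)$ and $G_J(\eta^\chi,X)$ are admissible, and*
$$
[B_J(\eta^\alpha,X,Y)]_p\lesssim P\sqrt L\,w(h)\,[X]_{p'}[Y]_{p''},\qquad [G_J(\eta^\chi,X)]_p\lesssim P\sqrt L\,w(h)\,[X]_{p'}.
$$

*Proof.* The law of $\zeta$ is translation invariant. Hence the mean of either vector is supported on $k\equiv0$, where the factor $\omega_1$ in (4) vanishes. This proves admissibility.

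By the product rule,
$$
\nabla B_J(\eta^\alpha,X,Y)=B_J(\cdot,X,Y)\nabla\eta^\alpha+B_J(\eta^\alpha,\cdot,Y)\nabla X+B_J(\eta^\alpha,X,\cdot)\nabla Y .
$$
Lemmas 2 and 3 bound the fluctuations of the three random matrices on the right. It remains to bound their means. By translation invariance, two Fourier coefficients are correlated only if their wavenumbers add up to $0$ modulo $2\pi$. By (6), the correlation is bounded by a constant times the product of the seminorms $[\cdot]_2$. In particular, each mean has at most two nonzero entries in every row and column.

The entries of $\mathbb EB_J(\eta^\alpha,\cdot,Y)$ are
$$\lesssim\epsilon[Y]_2\,N^{-1}\sum_{k_3}d(\omega_1-\omega_2-\omega_3)\lesssim w(h)[Y]_2,$$
by Lemma 1(a), or by $d\le h$ if $h<1$. The third matrix is symmetric to this one.

In $\mathbb EB_J(\cdot,X,Y)$ we have $k_3=-k_2$ or $k_3=2\pi-k_2$. The entries are therefore
$$
\lesssim\epsilon[X]_2[Y]_2\Big(|\omega_1|\,d(\omega_1)+N^{-1}\sum_{k_2}d(\omega_1-2\omega_2)\Big)\lesssim w(h)[X]_2[Y]_2 .
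$$

For $G_J$, the matrices $G_J(\cdot,X)$ and $G_J(\eta^\chi,\cdot)$ are centered, and the first bound of Lemma 3 suffices. Hölder's inequality finishes the proof. ∎

### 4.2 Higher orders

Set $n_*=\lceil L\rceil$, $P=(2n_*+1)L$ and $P_n=P/(2n+1)$. Then $P_n\ge L$ for $n\le n_*$. Moreover $1/P_n=1/P_a+1/P_b+1/P$ whenever $a+b=n-1$.

**Proposition 5.** *Let $1\le T\le N$ and $\lambda=C_1L^{7/2}\epsilon\sqrt T$, with $C_1$ a large constant. For $n\le n_*$ and $s,t\in[0,T]$, the vector $v_n(t)$ is admissible and*
$$
[v_n(t)]_{P_n}\le\lambda^n,\qquad[v_n(t)-v_n(s)]_{P_n}\le\lambda^n\,\frac{w(|t-s|)}{w(T)} .
$$

*Proof.* Let $c_n$ be the smallest constant that can replace $\lambda^n$ in both inequalities. Thus $c_0=1$. For $n\ge1$ the first inequality follows from the second, because $v_n(0)=0$.

Fix an interval $I\subset[0,T]$. Divide it into $2^\ell$ equal intervals $J$ with left endpoints $s_J$, and put
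$$
\Sigma_\ell=\sum_JB_J\big(\eta^\alpha,v_a(s_J),v_b(s_J)\big).
$$
As $\ell\to\infty$, these sums and their Jacobians converge, for each $\zeta$, to the corresponding integral over $I$ and its Jacobian.

Lemma 4 gives $[\Sigma_0]_{P_n}\lesssim P\sqrt L\,w(|I|)c_ac_b$. The difference $\Sigma_\ell-\Sigma_{\ell-1}$ is a sum of $2^\ell$ terms. Each is a $B_J$ with $|J|=h_\ell=2^{-\ell}|I|$, one of whose arguments is an increment over a time $h_\ell$. Hence
$$
\sum_{\ell\ge1}[\Sigma_\ell-\Sigma_{\ell-1}]_{P_n}\lesssim\frac{P\sqrt L\,c_ac_b}{w(T)}\sum_{\ell\ge1}\frac{|I|}{h_\ell}\,w(h_\ell)^2\lesssim PL^{3/2}c_ac_b\,\frac{\epsilon^2|I|}{w(T)} .
$$
Since $\epsilon^2|I|\le w(|I|)w(T)$, the right-hand side is $\lesssim PL^{3/2}w(|I|)c_ac_b$. The $G$ term is treated in the same way.

As $P\lesssim L^2$, we obtain, for $C_1$ large,
$$
c_n\le\frac\lambda6\Big(\sum_{a+b=n-1}c_ac_b+c_{n-1}\Big).
$$
The recursion $z_0=1$, $z_n=\sum_{a+b=n-1} z_az_b+z_{n-1}$ defines the Schröder numbers, which satisfy $z_n\le6^n$. Thus $c_n\le\lambda^n$. ∎

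### 4.3 The remainder

Let $V=\sum_{n\le n_*}v_n$.

**Proposition 6.** *Suppose $T=\epsilon^{-2}L^{-8}\ge1$. There is an event $\mathcal E$ of probability at least $1-N^{-20}$ on which the solution of (1) exists on $[0,T]$ and $\sup_{t\le T}|v(t)-V(t)|\le N^{-90}$.*

*Proof.* Here $\lambda=C_1L^{-1/2}$. Proposition 5 and Fatou's lemma give $[\dot v_n(t)]_{P_n}\le\lambda^n$. Cover $[0,T]$ by unit intervals. Since $T\le N$ and $P_n\ge L$, we get
$$\Big\|\sup_{t\le T}\|\nabla v_n(t)\|_{\rm op}\Big\|_{P_n}\lesssim\lambda^n.$$
By Markov's inequality, for a large constant $C$, the event
$$
\mathcal E=\big\{|\zeta|\le N,\ \ \|\nabla v_n(t)\|_{\rm op}\le C\lambda^n\text{ for all }n\le n_*,\ t\le T\big\}
$$
has the stated probability. On $\mathcal E$, Euler's identity for homogeneous polynomials gives $|v_n|\le CN\lambda^n$.

Write the equation in the interaction picture as $\dot v=\mathcal F_t(v)$. Then $\dot V=\mathcal F_t(V)-Z$, where $Z$ collects the terms of order greater than $n_*$. On $\mathcal E$,
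$$
|Z|+\|\partial Z/\partial u_0\|_{\rm op}\lesssim n_*^2N^3\lambda^{n_*}\le N^{-100}.
$$
The matrix $\Phi=\partial V/\partial u_0$ satisfies $\|\Phi-I\|_{\rm op}\le1/2$ and $\dot\Phi=D\mathcal F_t(V)\Phi-\partial Z/\partial u_0$. Substituting $v=V+\Phi y$ therefore cancels the linearized vector field. What remains is
$$
|\dot y|\lesssim N|y|^2+N^{-100}(1+|y|),\qquad y(0)=0 .
$$
By continuity, $|y|\lesssim N^{-99}$ on $[0,T]$. ∎

## 5 The three-wave+1 kinetic equation

Let $\tau=\epsilon^2t$. For an even function $e$ on $\mathbb T$, write $e^*(k)=e(2\pi-k)$. The kinetic equation is
$$
\partial_\tau e_1=\mathcal C[e]_1:=b_1(e_1^*-e_1)+\omega_1\int R\,d\mu_1, \tag{7}
$$
where
$$
b(k)=\frac{\omega(k)^2f_\chi(2k)}{4|\cos(k/2)|},\qquad R=\omega_1e_2e_3+\omega_2e_1e_3+\omega_3e_1e_2,
$$
$$
d\mu_1=\frac1{8\pi}f_\alpha(k_1+k_2+k_3)\,\delta(\omega_1+\omega_2+\omega_3)\,dk_2dk_3 .
$$
We set $b(\pm\pi)=0$. By (A1), $b\lesssim\omega^2$, and $b^*=b$.

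Equation (7) is the equation of [1], with $n_k=e(k)/(2\pi\omega_k)$, $|\alpha_k|^2=f_\alpha(k)/2\pi$ and $|\chi_k|^2=f_\chi(k)/2\pi$. The three possible sign patterns of $(\omega_2,\omega_3)$ give its three collision terms.

### 5.1 Validity up to the kinetic time, modulo logarithms

**Theorem 1.** *Assume (A1)–(A3), and let $N\ge\epsilon^{-2}$ be large. There is an event $\mathcal E$ of probability at least $1-N^{-20}$ such that the following holds for all $1\le t\le\epsilon^{-2}L^{-8}$. On $\mathcal E$ the solution of (1) exists up to time $t$, and*
$$
\max_{k\in\Lambda,\ k\not\equiv0}\Big|\mathbb E\big[\mathbf 1_{\mathcal E}|\hat u(k,t)|^2\big]-e_0(k)-\tau\,\mathcal C[e_0](k)\Big|\lesssim\tau\big(L^{14}\tau+t^{-1/6}\big). \tag{8}
$$
*Moreover, for every $\varphi:\Lambda\to[-1,1]$,*
$$
\operatorname{Var}\Big(\frac{\mathbf 1_{\mathcal E}}{N}\sum_k\varphi(k)\big(|\hat u(k,t)|^2-|\hat u_0(k)|^2\big)\Big)\lesssim\frac{L^7\tau}{N}. \tag{9}
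$$

The event $\mathcal E$ is needed because the cubic potential is unbounded below. For $1\ll t\le\epsilon^{-2}L^{-15}$, the relative error in (8) tends to zero. When $N\tau\gg L^7$, (9) shows that a single realization of the coefficients and the data follows the same law. In particular, the mean spectrum changes by only $O(L^{-2})$ before time $\epsilon^{-2}L^{-8}$.

*Proof.* We have $|\hat u(k,t)|=|\hat v(k,t)|$. By Proposition 6, (6) and Hölder's inequality, replacing $\mathbf 1_{\mathcal E}|\hat v|^2$ by $|\hat V|^2$ changes it by $O(N^{-5})$ in $L^2$. This is negligible in both estimates, since $\tau\ge1/N$ and $t\le N$.

Apply Proposition 5 with $T=t$, so that $\lambda=C_1L^{7/2}\sqrt\tau$. By (6),
$$|\mathbb E\,\hat v_a(k)\overline{\hat v_b(k)}|\lesssim\lambda^{a+b}.$$
These terms vanish for odd $a+b$, because $(\eta^\alpha,\eta^\chi)\mapsto-(\eta^\alpha,\eta^\chi)$ preserves the law. The terms with $a+b\ge4$ add up to $O(\lambda^4)=O(L^{14}\tau^2)$. The term $a=b=0$ is $e_0(k)$. Appendix A shows that the terms with $a+b=2$ add up to
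$$\tau\,\mathcal C[e_0](k)+O(\tau^2+\tau t^{-1/6}).$$
This proves (8).

For (9), put $Y=\sum_{1\le n\le n_*}\|\nabla v_n(t)\|_{\rm op}$. Then $\|Y\|_6\lesssim\lambda$ and $|V-u_0|\le Y|\zeta|$. The gradient of $N^{-1}\sum_k\varphi(k)(|\hat V|^2-|\hat u_0|^2)$ has length $\lesssim N^{-1}|\zeta|Y(1+Y)$, whose $L^2$ norm is $\lesssim\lambda N^{-1/2}$. Pisier's inequality gives (9). ∎

### 5.2 Global solutions and the equipartition of energy

**Theorem 2.** *Assume (A1) and $\min f_\alpha>0$. Let $e_0\in L^\infty(\mathbb T)$ be even and nonnegative, with mean value $\bar e>0$. Then (7) has a unique solution $e\in C^1([0,\infty);L^\infty)$ with $e(0)=e_0$. It is nonnegative, its mean is $\bar e$, and*
$$
\lim_{\tau\to\infty}\|e(\tau)-\bar e\|_{L^1(\mathbb T)}=0 .
$$

The limit is the Rayleigh–Jeans spectrum $n_k=\bar e/(2\pi\omega_k)$. Monotonicity of the entropy does not imply this conclusion by itself. A finite amount of energy can concentrate near $\omega=0$, where collisions are slow, and the entropy does not detect such a condensate. Excluding this is the main step of the proof.

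*Proof.* By evenness, we take $\omega_1>0$ in pointwise estimates.

**Existence.** By (2), $m_1:=\int d\mu_1\lesssim\log(8/\omega_1)$. Hence $\mathcal C$ is a bounded quadratic map on $L^\infty$, which gives local existence and uniqueness. Write
$$
\omega_1\int R\,d\mu_1=g_1-\Gamma_1e_1,\qquad g_1=\omega_1^2\int e_2e_3\,d\mu_1,\qquad\Gamma_1=-2\omega_1\int\omega_2e_3\,d\mu_1 .
$$
This gain–loss form preserves nonnegativity. Symmetrizing in the three wavenumbers shows that $\int e\,dk$ is conserved.

On the resonant set, $\omega_2\le2-\omega_1$. So $\rho(\omega_2)\lesssim\omega_1^{-1/2}$ whenever $\omega_2\ge-1$. The larger of $\omega_2,\omega_3$ is always at least $-1$, and only $\omega_2>0$ contributes to the negative part of $\Gamma_1$. Therefore
$$
g_1\lesssim\omega_1^{3/2}\|e\|_\infty,\qquad-\Gamma_1\lesssim\omega_1^{1/2}. \tag{10}
$$
Thus $\|e\|_\infty$ grows at most exponentially, and the solution is global.

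**Entropy.** Let $U(x)$ be the sum of $e$ over the two wavenumbers of frequency $x$. Then $g_1\gtrsim\omega_1^2(U*U)(\omega_1)$. On bounded time intervals $\Gamma+b$ is bounded, so $e(\tau)\ge c\,e_0+c\int_0^\tau g$.

At $\tau=0$, the function $U*U$ is continuous and positive at the origin. Hence $e\ge c(\tau)\omega^2$ on some interval $|\omega|\le a$, locally uniformly in $\tau>0$. The same argument extends such a bound from $a$ to $\min(3a/2,2)$. After finitely many steps it holds on all of $\mathbb T$.

We may therefore differentiate $\int\log e\,dk$ for $\tau>0$. The Bragg term contributes $\frac12\int b(e^*-e)^2/(ee^*)\ge0$. With $\gamma=\omega/e$, the collision term contributes $\mathcal D/3$, where
$$
\mathcal D=\int D_1\,dk_1,\qquad D_1=\int\frac{R^2}{e_1e_2e_3}\,d\mu_1=\int e_1e_2e_3(\gamma_1+\gamma_2+\gamma_3)^2\,d\mu_1 .
$$
This is the H-theorem of [1]. Since $\int\log e\le4\pi\log\bar e$, it gives
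$$
\int_1^\infty\mathcal D\,d\tau<\infty,\qquad\sup_{\tau\ge1}\int|\log e|\,dk<\infty . \tag{11}
$$

**Coercivity.** We claim that there is a constant $M$ with the following property. At each time $\tau\ge1$ there is $\theta\in[1/M,M]$ such that
$$
\int\omega^2e\,(e^{-1}-\theta)^2\,dk\lesssim\mathcal D . \tag{12}
$$

Let $d\nu=|\omega'|\,dk$ and $d\nu_3=\delta(\omega_1+\omega_2+\omega_3)\,d\nu(k_1)d\nu(k_2)d\nu(k_3)$. For fixed $k_1$, the measure of the pairs $(k_2,k_3)$ is $4(4-|\omega_1|)\ge8$, and this measure is at most a constant times $\mu_1$.

On odd functions $\phi\in L^2(\nu)$, consider the form $\int(\phi_1+\phi_2+\phi_3)^2d\nu_3$. It is the sum of a strictly positive multiplication operator and an integral operator with bounded kernel. Suppose the form vanishes at $\phi$. Integrating $\phi_1+\phi_2+\phi_3=0$ over $k_2,k_3$ shows that $\phi$ is a continuous function of $\omega$ alone. It then solves Cauchy's functional equation, so it is a multiple of $\omega$. By compactness of the integral operator, the form is at least $c\|\phi\|^2_{L^2(\nu)}$ for odd $\phi\perp\omega$.

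Call $k$ *good* if $1/M\le e(k)\le M$, and *bad* otherwise. By (11), the bad set has measure $O(1/\log M)$. Put $\phi=(\gamma-\theta\omega)\mathbf 1_{\rm good}$, with $\theta$ chosen so that $\phi\perp\omega$. This $\theta$ is a weighted average of $1/e$ over the good set, so it lies in $[1/M,M]$.

Triples of good wavenumbers contribute $O(M^3\mathcal D)$ to the form. The other triples contribute $O(\|\phi\|^2/\log M)$. For $M$ large, we conclude that $\|\phi\|^2\lesssim\mathcal D$. Finally, for any $k_1$, averaging over good pairs $(k_2,k_3)$ gives
$$
(\gamma_1-\theta\omega_1)^2\lesssim D_1/e_1+\|\phi\|^2 .
$$
Multiplying by $e_1$ and integrating proves (12).

**No condensation.** Put $H=2M$. Appendix B shows that, for some $\omega_*>0$ and all $\tau\ge1$,
$$
\int_{0<\omega_1<\omega_*,\ e_1>H}\Big(\omega_1\int R\,d\mu_1\Big)_+dk_1\lesssim\mathcal D . \tag{13}
$$
The Bragg term cannot increase $\max(e,e^*,H)$. Integrating (13) in time and using (11), we find that $\sup_{\tau\ge1}e(\tau,k)$ is integrable over $\{|\omega|<\omega_*\}$.

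**Convergence.** By (12) and the Cauchy–Schwarz inequality,
$$\int_{|\omega|\ge a}|e-1/\theta|\,dk\lesssim\sqrt{\mathcal D}/a.$$
The integrable bound just obtained controls the region $|\omega|<a$. So $e-1/\theta\to0$ in $L^1$ along any sequence of times on which $\mathcal D\to0$. Conservation of energy then forces $1/\theta\to\bar e$ along that sequence.

For general $\tau\to\infty$, (11) provides times $\tau'\le\tau$ with $\tau-\tau'\to0$ and $\mathcal D(\tau')\to0$. We have
$$
\log e(\tau)\ge\log e(\tau')-\int_{\tau'}^\tau(|\Gamma|+b)\,ds,\qquad\int_{|\omega|\le2-a}|\Gamma|\,dk\lesssim a^{-1/2}.
$$
Hence $(\bar e-e(\tau))_+\to0$ in measure, and so in $L^1$, since this function is bounded. As $e(\tau)$ has mean $\bar e$,
$$\|e(\tau)-\bar e\|_1=2\|(\bar e-e(\tau))_+\|_1\to0.\qquad∎$$

## 6 Conclusion

Random site-dependent coefficients make the α-FPUT chain transfer energy at a rate of order $\epsilon^2$. Up to a logarithmic fraction of the kinetic time, the transfer is given by the Bragg and three-wave+1 terms of [1]. This holds far from equilibrium and for individual realizations. When $f_\alpha$ is positive, the kinetic equation takes every bounded nonzero spectrum to equipartition, with no blow-up and no condensate at zero frequency.

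Two questions remain open. The first is to remove the logarithms and reach fixed $\tau>0$. The Bragg term may need correction there: in one-dimensional linear random media, interference causes departures from Boltzmann relaxation on the scattering time scale [17]. The second is to treat $f_\chi(0)>0$, or the unbounded power-law spectra simulated in [1]. In those cases the Bragg rate diverges at the band edge and introduces a shorter time scale.

## Appendix A: The second-order term

In this appendix $e=e_0$. Let $\Delta(\Omega)=|\int_0^te^{i\Omega s}ds|^2$. Then $F_t=\Delta/(2\pi t)$ is the Fejér kernel, and $F_t\lesssim d^2/t$ with $h=t$. We compute $\mathbb E|\hat v_1|^2+2\,\mathrm{Re}\,\mathbb E\,\overline{\hat v_0}\hat v_2$ from (4). Only the covariances of $\alpha$ and $\chi$ enter, and the mixed terms vanish. We use Wick's rule for $u_0$ and the identity
$$2\,\mathrm{Re}\int_0^t\!\int_0^se^{i\Omega(s-s')}ds'ds=\Delta(\Omega).$$

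Two contractions pair the two waves entering a single vertex with each other. The one in $\mathbb E|\hat v_1|^2$ is $O(\epsilon^2\omega_1^2\Delta(\omega_1))=O(\epsilon^2)$. The one involving $v_2$ is proportional to $\sum_{k_2}\omega_2f_\alpha(k_2)\Delta(\omega_2)$, which vanishes by oddness.

The other contractions give, after reversing the signs of $k_2$ and $k_3$,
$$
\frac{\epsilon^2\omega_1}{4N}\sum_{k_2}f_\chi(k_1+k_2)(\omega_1e_2+\omega_2e_1)\,\Delta(\omega_1+\omega_2)
+\frac{\epsilon^2\omega_1}{4N^2}\sum_{k_2,k_3}f_\alpha(k_1+k_2+k_3)\,R\,\Delta(\omega_1+\omega_2+\omega_3).
$$
The terms without $e_1$ come from $|\hat v_1|^2$, and the others from $v_2$.

In each variable, the summands have size and total variation $O(t^2)$. Restoring the modes $0,2\pi$ and replacing $N^{-1}\sum$ by $(2\pi)^{-1}\int$ therefore costs $O(\epsilon^2t^2/N)=O(\tau^2)$. The result is $\tau$ times
$$
\frac{\omega_1}{4}\int f_\chi(k_1+k_2)(\omega_1e_2+\omega_2e_1)F_t(\omega_1+\omega_2)\,dk_2+\frac{\omega_1}{8\pi}\iint f_\alpha\,R\,F_t(\omega_1+\omega_2+\omega_3)\,dk_2dk_3 .
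$$
Replacing $F_t$ by a Dirac delta gives $\mathcal C[e]_1$. It remains to bound the error uniformly in $k_1$.

**The three-wave+1 term.** Fix $k_1$ and put
$$W(y)=\iint f_\alpha R\,\delta(y+\omega_2+\omega_3)\,dk_2dk_3.$$
By (2), $|W(y)|\lesssim\log(8/|y|)$. We must compare $\omega_1(F_t*W)(\omega_1)$ with $\omega_1W(\omega_1)$. Moving the factor $\omega_1$ inside the convolution, where it becomes $y$, costs $O(t^{-1}\|d\|_2\|W\|_2)=O(t^{-1/2})$.

The function $yW(y)$ is bounded, and it is Hölder continuous of exponent $1/4$ on $[-3,3]$. To see this, smoothly remove the regions where $|\omega_2|$ or $|\omega_3|$ is within a small distance $a$ of $2$. The retained part of $W$ has Lipschitz constant $O(a^{-3/2})$. The removed part is $O(\sqrt{a/|y|})$ for $Ca\le|y|\le3$, and it is logarithmically bounded for smaller $|y|$. It thus contributes $O(\sqrt a)$ to $yW(y)$. To compare two points $y,y'$, take $a$ of order $|y-y'|^{1/2}$.

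Convolution with the Fejér kernel therefore gives an error $O(t^{-1/4})$.

**The Bragg term.** Let $\Omega=\omega_1+\omega_2$, so that $\omega_1e_2+\omega_2e_1=\omega_1(e_2-e_1)+\Omega e_1$. The last term contributes $O(t^{-1/2})$ by Lemma 1(a). Put $a=t^{-1/6}$.

If $|\omega_1'|\le a$, then $|e_2-e_1|\lesssim a+|\Omega|^{1/2}$, because $e$ is even and Lipschitz. By (3) and Lemma 1(a),(d), the integral is $O(a+t^{-1/2})$. Its limit is $O(a)$.

If $|\omega_1'|>a$, the region $|\Omega|>a^2/2$ contributes $O(a^{-4}/t)$. In the remaining region $|\omega_2'|\gtrsim a$, and we use $\Omega$ as the variable. The density multiplying $F_t$ is then $O(a^{-1})$, with Lipschitz constant $O(a^{-3})$. The error is $O(a^{-3}t^{-1}\log(2t))$.

The total error in the second-order term is $O(\tau^2+\tau t^{-1/6})$, as claimed.

## Appendix B: Absence of condensation

We prove (13) at a fixed time $\tau\ge1$, with $\omega_*$ a small constant. Since $H=2M$, (12) implies
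$$
\int_{e>H}\omega^2e\,dk\lesssim\mathcal D . \tag{14}
$$

**Very low frequencies.** Let $a=\min(\omega_*,\mathcal D^4)$. Integrating the delta function against $k_1$ gives $\int_{0<\omega_1<a}g_1\,dk_1\lesssim a^2$. Together with (10), this shows that the region $\omega_1<a$ contributes to (13) at most
$$Ca^{1/2}\le C\min(1,\mathcal D^2)\le C\mathcal D.$$

From now on, $\mathcal D^4\le\omega_1<\omega_*$ and $e_1>H$. We divide the pairs $(k_2,k_3)$ into two classes.

**Pairs with $\max(e_2,e_3)>H$.** By symmetry, assume $e_3\ge e_2$. If $\omega_3>0$, then $\omega_2e_3+\omega_3e_2\le-\omega_1e_3\le0$. If $\omega_3\le0$, the same quantity is at most $\omega_2e_3$. Thus
$$
\omega_1R\le\omega_1^2e_2e_3+\omega_1(\omega_2)_+e_1e_3 .
$$
We integrate this over $k_1,k_2,k_3$.

In the second term, $|\omega_3|=\omega_1+\omega_2$ and $\rho(\omega_2)\lesssim\omega_1^{-1/2}$, with $\rho(\omega_2)\lesssim1$ if $\omega_2\le1$. Hence $\omega_1\omega_2\rho(\omega_2)\lesssim\omega_3^2$. Integrating the delta function against $k_2$ and using (14) gives $O(\mathcal D)$.

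For the first term there are three cases.

* If $|\omega_3|\ge\omega_1/2$, use $\omega_1^2\lesssim\omega_3^2$ and integrate the delta function against $k_1$.
* If $|\omega_3|<\omega_1/2$ and $e_2>H$, do the same with $\omega_1^2\lesssim\omega_2^2$.
* Otherwise $e_2\le e_1$ and $|\omega_2|<2\omega_*$. Bound the term by $\omega_1^2e_1e_3$ and integrate the delta function against $k_2$.

Each case gives $O(\mathcal D)$, by (14) and conservation of energy.

**Pairs with $e_2,e_3\le H$.** By the Cauchy–Schwarz inequality, these pairs contribute at most $H\omega_1(e_1m_1D_1)^{1/2}$ to $\omega_1\int R\,d\mu_1$. Since $m_1\lesssim\log(1/\omega_1)$, this is $O(D_1)$ provided that
$$
D_1\gtrsim\omega_1^2e_1\log(1/\omega_1). \tag{15}
$$
Integration in $k_1$ then completes the proof of (13). The logarithm in $m_1$ comes from the band edge, and we recover it there one dyadic scale at a time.

Restrict $\gamma=\omega/e$ to the branch $0<k<\pi$, and view it as a function of the frequency $x\in[1,2]$. Put $\tilde\gamma=\min(\gamma,2\theta)$. Treating the cases $e\ge1/(2\theta)$ and $e<1/(2\theta)$ separately, we obtain from (12)
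$$
\int_1^2|\tilde\gamma(x)-\theta x|^2\,dx\lesssim\mathcal D\le\omega_1^{1/4}. \tag{16}
$$
Consider the triples on this branch and its mirror image with $\omega_2=x$ and $\omega_3=-(x+\omega_1)$. Define
$$
E(x)=\tilde\gamma(x+\omega_1)-\tilde\gamma(x)-\gamma_1 .
$$
If $E(x)>0$, then $y:=\gamma(x)+\gamma_1<\tilde\gamma(x+\omega_1)\le2\theta$. The function $z\mapsto(z-y)^2/z$ increases for $z\ge y$. Therefore
$$
e_2e_3(\gamma_1+\gamma_2+\gamma_3)^2\ge\frac{(\gamma(x+\omega_1)-y)^2}{y\,\gamma(x+\omega_1)}\ge\frac{E(x)^2}{4\theta^2}. \tag{17}
$$

Let $s$ be dyadic with $\omega_1^{1/20}\le s\le1/4$. Let $\psi$ be the tent function of height one on $[2-2s,2-s]$. Then
$$
\int\psi E\,dx=(\theta\omega_1-\gamma_1)\int\psi\,dx+\int(\tilde\gamma(x)-\theta x)\big(\psi(x-\omega_1)-\psi(x)\big)\,dx .
$$
Since $e_1>2M$, we have $\gamma_1\le\theta\omega_1/2$, so the first term is $\gtrsim\omega_1s$. By (16), the second term is $O(\omega_1^{9/8}/s)$, which is negligible in comparison when $\omega_*$ is small. The Cauchy–Schwarz inequality gives
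$$\int_{2-2s}^{2-s}E_+^2\,dx\gtrsim\omega_1^2s.$$

On this interval, $\rho(x)\rho(x+\omega_1)\gtrsim1/s$. By (17), each dyadic $s$ therefore contributes at least $c\,\omega_1^2$ to $D_1/e_1$. There are at least $c\log(1/\omega_1)$ such scales, which proves (15). ∎

## References

[1] L. Migliorelli, G. Dematteis, S. Chibbaro, M. Onorato, Resonant interactions in the α-FPUT lattice with site-dependent coefficients, arXiv:2605.24268.

[2] E. Fermi, J. Pasta, S. Ulam, with M. Tsingou, Studies of nonlinear problems, Los Alamos report LA-1940 (1955).

[3] M. Onorato, Y. V. Lvov, G. Dematteis, S. Chibbaro, Wave Turbulence and thermalization in one-dimensional chains, arXiv:2305.18215.

[4] P. Germain, J. La, A. Menegaki, A review on the kinetic theory of oscillator chains, arXiv:2606.01358.

[5] Z. Wang, W. Fu, Y. Zhang, H. Zhao, Wave-turbulence origin of the instability of Anderson localization against many-body interactions, Phys. Rev. Lett. 124, 186401 (2020).

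[6] Y. Deng, Z. Hani, Full derivation of the wave kinetic equation, Invent. Math. 233 (2023).

[7] K. Vassilev, One-dimensional wave kinetic theory (2025).

[8] Y. Deng, A. D. Ionescu, F. Pusateri, On the wave turbulence theory of 2D gravity waves, II: propagation of randomness, preprint (2025).

[9] K. Vassilev, B. Wu, Rigorous derivation of the wave kinetic equation for full β-FPUT system, arXiv:2605.19308.

[10] P. Germain, J. La, A. Menegaki, Stability of Rayleigh–Jeans equilibria in the kinetic FPU equation, arXiv:2409.01507.

[11] G. Staffilani, M.-B. Tran, Entropy structures and long-time relaxation for 3-wave kinetic equations, arXiv:2605.10788.

[12] A. Black, R. Drogin, F. Hernández, Tail bounds for the Dyson series of random Schrödinger equations, arXiv:2502.02566.

[13] Y. Deng, A. R. Nahmod, H. Yue, Random tensors, propagation of randomness, and nonlinear dispersive equations, Invent. Math. 228 (2022).

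[14] G. Pisier, Probabilistic methods in the geometry of Banach spaces, in Probability and Analysis, Lecture Notes in Math. 1206, Springer (1986).

[15] J. A. Tropp, User-friendly tail bounds for sums of random matrices, Found. Comput. Math. 12 (2012).

[16] M. Gubinelli, Controlling rough paths, J. Funct. Anal. 216 (2004).

[17] T. Prat, D. Delande, N. Cherroret, Quantum boomeranglike effect of wave packets in random media, arXiv:1704.05241.
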